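# Large-data scattering for the radial mass-critical fractional Hartree equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global well-posedness and scattering for the mass-critical Hartree equation of order $\alpha$ with radial $L^2(\mathbb R^n)$ data, for all $n\ge2$ and $1<\alpha<n$. The data are arbitrary in the defocusing case. In the focusing case their mass is below that of the ground state, and this threshold is sharp. The spacetime bounds are polynomial in the mass and in the inverse distance to the threshold. The proof is a direct a priori estimate, based on a virial identity truncated in the spectrum of the dilation generator.

## 1. Introduction

Let $D=|\nabla|$, $S(t)=e^{-itD^\alpha}$ and $\mu=\pm1$. We study

$$
i\partial_tu=D^\alpha u+\mu F(u),\qquad F(u)=(|x|^{-\alpha}*|u|^2)u,\qquad u(0)=\varphi\in L^2_{\rm rad}(\mathbb R^n).\tag{1.1}
$$

Put

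$$
M(u)=\|u\|_2^2,\qquad P(u)=\iint\frac{|u(x)|^2|u(y)|^2}{|x-y|^\alpha}\,dx\,dy,\qquad E(u)=\tfrac12\|D^{\alpha/2}u\|_2^2+\tfrac\mu4P(u).
$$

Let $M_*>0$ be the largest constant such that

$$
P(u)\le \frac{2}{M_*}M(u)\|D^{\alpha/2}u\|_2^2\qquad\text{for all }u\in H^{\alpha/2}_{\rm rad}.\tag{1.2}
$$

This is the ground state mass (see Section 6). A *solution* on an interval $I$ is a function $u\in C(I;L^2_{\rm rad})$ with $P(u)\in L^1_{\rm loc}(I)$ that satisfies Duhamel's formula.

### Previous results

Cho, Hajaiej, Hwang and Ozawa [2] proved global well-posedness for small radial $L^2$ data when $\frac{2n}{2n-1}<\alpha<2$. Herr and Yang [7] proved global well-posedness and scattering for small radial $L^2$ data when $n=3$ and $1<\alpha\le2$. By their bilinear estimate, their solutions are solutions in the above sense. For $\frac{2n}{2n-1}<\alpha<2$, Cho, Hwang, Kwon and Lee [3] studied the minimal mass of a non-scattering solution by profile decomposition, without determining it.

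For $\alpha=2$ and $n\ge3$, large-data scattering (below the ground state mass if $\mu=-1$) is due to Miao, Xu and Zhao [11] for radial data, and to Ma, Miao, Rosenzweig and Zheng [10] for general data. These proofs use concentration compactness and give no explicit spacetime bound. For $\alpha\ne2$, I know of no scattering theorem for (1.1) that covers general large radial $L^2$ data.

### New results

**Theorem 1.** *Let $n\ge2$, $1<\alpha<n$, $\varphi\in L^2_{\rm rad}(\mathbb R^n)$ and $M=M(\varphi)$. If $\mu=1$, put $\varepsilon=1$. If $\mu=-1$, assume $M<M_*$ and put $\varepsilon=1-M/M_*$. Then (1.1) has a unique global solution, and*

$$
\int_{\mathbb R}\Big(P(u(t))+\big\||x|^{-\alpha/2}u(t)\big\|_2^2\Big)dt\le C\Big(\frac{1+M}{\varepsilon}\Big)^{C},\qquad C=C(n,\alpha).\tag{1.3}
$$

*There are $\varphi_\pm\in L^2_{\rm rad}$ such that $\|u(t)-S(t)\varphi_\pm\|_2\to0$ as $t\to\pm\infty$. The flow map is smooth. The maps $\varphi\mapsto\varphi_\pm$ are diffeomorphisms of $L^2_{\rm rad}$ if $\mu=1$, and of the ball $\{M<M_*\}$ if $\mu=-1$.*

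This removes the smallness assumption from the main theorem of [7] and extends it to all $n\ge2$ and $1<\alpha<n$. For $\alpha=2$, the new part is the polynomial bound (1.3).

Neither hypothesis can be dropped in the focusing case.

**Proposition 2.** *Let $\mu=-1$, $n\ge2$ and $1<\alpha<n$.*

*(a) There is a radial global solution of mass $M_*$ that does not scatter.*

*(b) If $\alpha<2$, there are non-radial global solutions of arbitrarily small mass that do not scatter.*

### Method

Let $A=-i(x\cdot\nabla+n/2)$. Formally, $\frac{d}{dt}\langle u,Au\rangle=2\alpha E(u)$. We replace $A$ by $f_R(A)$, where $f_R$ is a bounded analytic function with $f_R'=\psi_R^2$. The resulting functional is bounded on $L^2$ and scale invariant. We show that its derivative equals $2\alpha E(\psi_R(A)u)$ up to errors that can be absorbed when $R$ is large. For this, $f_R'$ must be integrable but decay slowly. For $n\ge3$ the functional is monotone in time. The case $n=2$ is borderline and needs an additional dispersive estimate.

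Positive commutators with bounded analytic functions of $A$ were used by Soffer [14] and by Liu and Soffer [9]. The Mellin diagonalization in Section 2 is classical; see Yafaev [15]. Section 5 is in the spirit of Dodson's long-time Strichartz estimates [5], with the spectrum of $A$ in place of the frequency. Proposition 2(b) adapts the small travelling waves known for power nonlinearities [1, 13].

**Notation.** Throughout,

$$a=\alpha/2,\qquad b=\alpha/4,\qquad \mathcal H=H^a_{\rm rad}(\mathbb R^n),\qquad \langle k\rangle=(1+k^2)^{1/2}.$$

Inner products are antilinear in the first entry. The letters $L,N,N_j$ denote dyadic numbers $\ge1$, and $\Delta_N$ are smooth inhomogeneous Littlewood–Paley projections on $\mathbb R$. Implicit constants depend only on $n,\alpha$ and on parameters chosen in terms of them. They never depend on $R$, $M$ or the time interval.

## 2. Logarithmic coordinates

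For radial $u$ and $c\in\mathbb R$, set

$$
T_cu(s)=|\mathbb S^{n-1}|^{1/2}e^{(n/2-c)s}u(e^se_1),\qquad s\in\mathbb R .
$$

We always write

$$v=T_0u,\qquad z=T_bu,\qquad w=T_au.$$

The map $T_0:L^2_{\rm rad}\to L^2(\mathbb R)$ is unitary and carries $A$ to $-i\partial_s$, which we also call $A$. Note that $\|w\|_2=\||x|^{-a}u\|_2$.

Let $c>0$, let $h$ be bounded and holomorphic near the strip $-c\le\operatorname{Im}\zeta\le0$, and suppose $g,e^{-cs}g\in L^2(\mathbb R)$. Then

$$
e^{-cs}h(A)g=h(A-ic)(e^{-cs}g).\tag{2.1}
$$

For $g\in C_c^\infty$ this is a contour shift in the Fourier inversion formula. The general case follows by density.

### The kinetic and potential energies

Let $0<\lambda<n$ and $|x|=e^s$. The mean of $|x-y|^{-\lambda}$ over $|y|=e^{s'}$ is $e^{-\lambda(s+s')/2}W_\lambda(s-s')$, where

$$
W_\lambda(s)=\frac1{|\mathbb S^{n-1}|}\int_{\mathbb S^{n-1}}\big(4\sinh^2(s/2)+|\vartheta-e_1|^2\big)^{-\lambda/2}d\vartheta .
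$$

This function is even and integrable. Polar coordinates, Riesz's composition formula and Stirling's formula give

$$
\widehat W_\lambda(k)=c\int_{\mathbb R^n}|e_1-y|^{-\lambda}|y|^{-n+\lambda/2-ik}dy
=c'\,\frac{|\Gamma(\frac\lambda4+\frac{ik}2)|^2}{|\Gamma(\frac n2-\frac\lambda4+\frac{ik}2)|^2}\sim\langle k\rangle^{\lambda-n}.
$$

For radial $G\in C_c^\infty(\mathbb R^n\setminus\{0\})$ we have $T_aD^{-\alpha}G=c\,W_{n-\alpha}*T_{-a}G$. Hence

$$\|G\|_{\dot H^{-a}}^2=\int m^{-1}|\widehat{T_{-a}G}|^2dk,\qquad\text{where } m(k)\sim\langle k\rangle^\alpha$$

is a constant multiple of $1/\widehat W_{n-\alpha}$. By density and duality, $T_a:\dot H^a_{\rm rad}\to H^a(\mathbb R)$ is an isomorphism, and

$$
\langle D^au_1,D^au_2\rangle=\langle T_au_1,m(A)T_au_2\rangle .\tag{2.2}
$$

Fix $\nu\in(0,1)$ with

$$
\nu=2-\alpha\quad(n=2),\qquad\quad 2-\alpha<\nu<n-\alpha\quad(n\ge3).
$$

Put $p=4/(1+\nu)\in(2,4)$ and $\tau=\alpha+\nu-2$. Thus $\tau=0$ if $n=2$, and $0<\tau<\alpha-1$ if $n\ge3$. By the formulas above, $W:=W_\alpha$ satisfies

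$$
0\le W(s)\lesssim e^{-a|s|}(1+|s|^{\nu-1}),\qquad |\widehat W(k)|\lesssim\langle k\rangle^{-\nu}.\tag{2.3}
$$

Define

$$\Lambda(z_1,z_2,z_3,z_4)=\int\bar z_1z_2\;W*(\bar z_3z_4)\,ds.$$

The potential $|x|^{-\alpha}*|u|^2$ equals $e^{-as}(W*|z|^2)(s)$ at $|x|=e^s$. Together with the one-dimensional Hardy–Littlewood–Sobolev inequality, this gives

$$
T_{-b}F(u)=(W*|z|^2)z,\qquad P(u)=\Lambda(z,z,z,z),\qquad|\Lambda(z_1,\dots,z_4)|\lesssim\prod_j\|z_j\|_p.\tag{2.4}
$$

### Truncated kinetic energy

Let $0<\eta<\alpha-1$, to be fixed later, and put

$$\beta=1+\eta,\qquad\gamma=(\alpha-\beta)/2>0.$$

For $R\ge1$ define

$$
K_R=K_R(u)=\int\langle k\rangle^\alpha\langle k/R\rangle^{-\beta}|\widehat w|^2dk\sim\int\langle k\rangle^{2\gamma}\min(\langle k\rangle,R)^\beta|\widehat w|^2dk .
$$

Then

$$
\|w\|_{H^\gamma}^2=K_1\le K_R,\qquad K_N\le\max(1,N/R)^\beta K_R.\tag{2.5}
$$

We use the entire functions $\chi_N(\zeta)=\big((\alpha^2+\zeta^2)/N^2\big)^ne^{-\zeta^2/N^2}$ as substitutes for dyadic cutoffs. For $|y|\le a$,

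$$
|\chi_N(k+iy)|\sim(\langle k\rangle/N)^{2n}e^{-k^2/N^2},\qquad|\chi_N'(k+iy)|\lesssim N^{-1}e^{-k^2/(2N^2)}.\tag{2.6}
$$

By (2.1), $\|\Delta_Nz\|_2^2\lesssim\langle z,\chi_N(A)z\rangle=\langle v,\chi_N(A-ib)w\rangle$. Cauchy–Schwarz gives

$$
\|\Delta_Nz\|_2^4\lesssim N^{-\alpha}M(u)K_N(u).\tag{2.7}
$$

With Bernstein's inequality, this shows that $T_b:\mathcal H\to L^p$ is bounded. For $G\in\mathcal H^*$ and $c\in\{a,b\}$, we write $T_{-c}G=g$ if $\langle\phi,G\rangle=\langle T_c\phi,g\rangle$ for all $\phi\in\mathcal H$.

### The virial multiplier

For $R\ge R_0$, where $R_0$ is a large constant, put

$$
\psi_R(\zeta)=(1+\zeta^2/R^2)^{-\beta/4},\qquad f_R(\zeta)=\int_0^\zeta\psi_R(\xi)^2d\xi\qquad(|\operatorname{Im}\zeta|<R/2).
$$

We have $|\psi_R'/\psi_R|\lesssim(R+|\zeta|)^{-1}$ and $\beta>1$. Hence, for $|y|\le a$,

$$
\begin{gathered}
\psi_R(k+iy)=\langle k/R\rangle^{-\beta/2}\big(1+O(R^{-1})\big),\\
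|1-\psi_R(k+iy)|\lesssim\min(1,\langle k\rangle/R),\qquad|f_R(k+iy)|\lesssim\min(\langle k\rangle,R).
\end{gathered}\tag{2.8}
$$

In particular,

$$
2\operatorname{Im}f_R(k+ia)=2\operatorname{Re}\int_0^a\psi_R(k+iy)^2dy=\alpha\langle k/R\rangle^{-\beta}\big(1+O(R^{-1})\big).\tag{2.9}
$$

Write $d_N=\min(N,R)$. Mikhlin's theorem gives

$$
\|\psi_R(A-ib)g\|_p+R^{-1}\|f_R(A-ib)g\|_p\lesssim\|g\|_p,\qquad\|f_R(A-ib)\Delta_Ng\|_p\lesssim d_N\|\Delta_Ng\|_p.\tag{2.10}
$$

## 3. Linear estimates and local theory

Consider $i\partial_tu=D^\alpha u+G$. Suppose first that $u(t_0)\in H^\infty_{\rm rad}$ and $T_{-b}G\in C_c^\infty(\mathbb R_t\times\mathbb R_s)$. Let $h=1$ or $h=f_R$. By (2.1) and (2.2), $h(A)$ preserves $\mathcal H$. Since $\frac d{dt}\langle u,h(A)u\rangle=2\operatorname{Im}\langle h(A)u,D^\alpha u+G\rangle$, the same two formulas give

$$
\langle u,h(A)u\rangle\Big|_{t_0}^{t_1}=2\int_{t_0}^{t_1}\Big(\int\operatorname{Im}h(k+ia)\,m(k)|\widehat w|^2dk+\operatorname{Im}\langle h(A-ib)z,T_{-b}G\rangle\Big)dt.\tag{3.1}
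$$

**Lemma 3.** *There is $\kappa\in(0,1)$, independent of $\eta$, such that every radial free solution $u=S(t)\varphi$ satisfies*

$$\|w\|_{L^2_tH^\gamma}+\sup_NN^\kappa\|\Delta_Nz\|_{L^4_tL^p}\lesssim\|\varphi\|_2 .$$

*Proof.* The bound on $w$ follows from (3.1) with $G=0$ and $h=f_{R_0}$, from (2.9), and from density. It holds for every $\gamma\in(0,\frac{\alpha-1}2)$. By (2.5) and (2.7), for every such $\gamma$,

$$
\|\Delta_Nz\|_{L^4_tL^2}\lesssim N^{-\gamma/2}\|\varphi\|_2.\tag{3.2}
$$

Bernstein's inequality from $L^2$ to $L^p$ costs $N^{(1-\nu)/4}$. If $n\ge3$, then $1-\nu<\alpha-1$, and the lemma follows.

Let $n=2$. By interpolation with (3.2) at $\gamma=(\alpha-1)/4$, it suffices to prove $\|z\|_{L^4_tL^r}\lesssim\|\varphi\|_2$ for some $r>p$.

Assume first that $\|\varphi\|_2=1$ and that $\widehat\varphi$ is supported in $1\le|\xi|\le e$. For such radial $\varphi$, the Strichartz estimate of Guo and Wang [6] gives

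$$\|S(t)\varphi\|_{L^4_tL^r_x(\mathbb R\times\mathbb R^2)}\lesssim1\qquad(3<r\le\infty).$$

Also, Plancherel's theorem in $t$ and the Bessel bound $|J_0(y)|\lesssim y^{-1/2}$ give $\|u(\cdot,x)\|_{L^2_t}\lesssim|x|^{-1/2}$. Interpolating with the $L^\infty_tL^2_x$ bound, we get $\|u\|_{L^4_tL^2(|x|\sim e^j)}\lesssim e^{j/4}$. So $Z_j(r):=\|z\|_{L^4_tL^r([j,j+1])}$ satisfies

$$
Z_j(r)\lesssim e^{j(1-b-2/r)}\quad(3<r\le\infty),\qquad Z_j(2)\lesssim e^{j(1/4-b)}.
$$

For $j\le0$ and any $r$, we have $Z_j(r)\le Z_j(\infty)\lesssim e^{-(1-b)|j|}$.

For $j\ge0$, compare the exponents with $\frac34-b-\frac1r$. This expression is affine in $1/r$ and vanishes at $r=p$. It equals $\frac14-b$ at $r=2$, and it strictly exceeds $1-b-\frac2r$ when $r<4$. Hölder's inequality between $2$ and a fixed $r_1\in(\max(3,p),4)$ therefore gives a negative exponent at $r=p$, and hence at some $r>p$. For this $r$ we have $Z_j(r)\lesssim e^{-c|j|}$ for all $j\in\mathbb Z$, with $c>0$.

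In general, write $\varphi=\sum_l\varphi_l$ with $\widehat\varphi_l=1_{\{e^l\le|\xi|<e^{l+1}\}}\widehat\varphi$. The scaling of the equation translates $s$ and preserves the $L^4_tL^r$ norm of $z$. Hence $Z_j(r)\lesssim\sum_le^{-c|j+l|}\|\varphi_l\|_2$. By the Minkowski and Young inequalities, $\|z\|_{L^4_tL^r}\le\|Z_j(r)\|_{\ell^2_j}\lesssim\|\varphi\|_2$. ∎

Write $|x|^{-\alpha}=J*J$ with $J=c|x|^{-(n+\alpha)/2}\ge0$. Then

$$\|u\|_{\mathcal C}:=P(u)^{1/4}=\|(J*|u|^2)^{1/2}\|_4$$

is a norm. Let $\|G\|_{\mathcal C^*}=\sup\{|\langle\phi,G\rangle|:\phi\in\mathcal H,\ \|\phi\|_{\mathcal C}\le1\}$. The Cauchy–Schwarz and Hölder inequalities give

$$
\|(|x|^{-\alpha}*(\bar u_1u_2))u_3\|_{\mathcal C^*}\le\|u_1\|_{\mathcal C}\|u_2\|_{\mathcal C}\|u_3\|_{\mathcal C}.\tag{3.3}
$$

By (2.4), $\|u\|_{\mathcal C}\lesssim\|z\|_p$ and $\|G\|_{\mathcal C^*}$ dominates the norm

$$\|G\|_{\mathcal N}:=\sup\{|\langle\phi,G\rangle|:\phi\in\mathcal H,\ \|T_b\phi\|_p\le1\}=\|T_{-b}G\|_{p'},$$

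that is, $\|G\|_{\mathcal N}\lesssim\|G\|_{\mathcal C^*}$.

The Christ–Kiselev lemma [4] states that the retarded part of an integral operator bounded from $L^{q_1}_t$ to $L^{q_2}_t$ (with Banach space values) is bounded if $q_1<q_2$. Combining it with Lemma 3 and duality, we find that solutions of $i\partial_tu=D^\alpha u+G$ on any interval containing $t_0$ satisfy

$$
\|u\|_{L^\infty_tL^2}+\|w\|_{L^2_tH^\gamma}+\|z\|_{L^4_tL^p}\lesssim\|u(t_0)\|_2+\|T_{-b}G\|_{L^{4/3}_tL^{p'}},\tag{3.4}
$$

$$
N^\kappa\|\Delta_Nz\|_{L^4_tL^p}\lesssim\|u(t_0)\|_2+\|T_{-a}G\|_{L^2_tH^{-\gamma}}.\tag{3.5}
$$

**Local theory.** By (3.3) and (3.4), the Duhamel map is a contraction on the set of $u\in C_b(I;L^2_{\rm rad})$ with small $L^4_t\mathcal C$ norm, provided the free evolution is small in $L^4(I;\mathcal C)$. By Lemma 3, this proviso holds for any data on a short interval, and also on a neighbourhood of $t=\pm\infty$. We obtain local existence, uniqueness and smooth dependence, both for the initial value problem and for prescribed scattering data.

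If $\int P(u)\,dt$ is finite over the maximal lifespan, then $S(-t)u(t)$ has $L^2$ limits at both ends, by (3.3) and (3.4). Hence $u$ is global and scatters.

Finally, let $u$ be a solution on a compact interval. By (3.3), $T_{-b}F(u)\in L^{4/3}_tL^{p'}$. By (3.4), $w\in L^2_tH^\gamma$ and $z\in L^4_tL^p$. Approximate $u(t_0)$ and $T_{-b}F(u)$ by smooth functions. Using (3.4), (2.9) and (2.10) to pass to the limit, we see that (3.1) holds for $u$, with $G=\mu F(u)$. Taking $h=1$ gives conservation of mass.

## 4. The a priori estimate

Write $\mathsf f=f_R(A-ib)$ and $\Psi=\psi_R(A-ib)$. Define the quadrilinear form

$$
\mathcal E_R(z_1,\dots,z_4)=\frac i2\sum_{j=1}^4(-1)^j\Lambda(z_1,\dots,\mathsf fz_j,\dots,z_4)-a\,\Lambda(\Psi z_1,\dots,\Psi z_4),
$$

and put $\mathcal E_R(z)=\mathcal E_R(z,z,z,z)$. The form $\Lambda$ is invariant under $(z_1,z_2)\leftrightarrow(z_3,z_4)$. So (2.1) and (2.4) give

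$$
\mathcal E_R(z)=2\operatorname{Im}\langle\mathsf fz,T_{-b}F(u)\rangle-aP(\psi_R(A)u).
$$

By (2.1), (2.2) and (2.8),

$$
\|D^a\psi_R(A)u\|_2^2=\int m|\psi_R(k-ia)|^2|\widehat w|^2dk\sim K_R.
$$

Using (2.8) and (2.9), we can therefore rewrite (3.1), for solutions of (1.1), as

$$
\langle u,f_R(A)u\rangle\Big|_{t_0}^{t_1}=\int_{t_0}^{t_1}\Big(2\alpha E(\psi_R(A)u)+\mu\,\mathcal E_R(z)+O(R^{-1}K_R)\Big)dt.\tag{4.1}
$$

The key estimate is the following.

**Proposition 4.** *One can fix $\eta$ and $\delta\in(0,1]$, depending only on $n$ and $\alpha$, so that the following holds. Let $u$ be a solution of mass $M$ on a compact interval $I$, let $R\ge R_0$, and put*

$$\mathcal K=\int_IK_R(u(t))\,dt,\qquad B=(1+M)^4(R+\mathcal K).$$

*Then*

$$\int_I|\mathcal E_R(z)|\,dt\lesssim R^{-\delta}B,\qquad\|z\|_{L^4(I;L^p)}^4\lesssim B.$$

*Proof of Theorem 1, assuming Proposition 4.* Since $0<\psi_R\le1$ on $\mathbb R$, we have $M(\psi_R(A)u)\le M$. Using (1.2) when $\mu=-1$, we get

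$$2E(\psi_R(A)u)\ge\varepsilon\|D^a\psi_R(A)u\|_2^2\gtrsim\varepsilon K_R.$$

The left side of (4.1) is $O(RM)$. So on every compact subinterval $I$ of the lifespan,

$$
\varepsilon\mathcal K\lesssim RM+(1+M)^4R^{-\delta}(R+\mathcal K).
$$

The local theory shows that $\mathcal K<\infty$. Take $R=(C_1(1+M)^4/\varepsilon)^{1/\delta}$ with $C_1$ large. The term containing $\mathcal K$ on the right is absorbed, and

$$\mathcal K\lesssim\varepsilon^{-1}(1+M)R,$$

uniformly in $I$. By (2.4), (2.5) and the second bound of Proposition 4, (1.3) holds on the maximal lifespan. Hence $u$ is global and scatters.

A solution constructed from scattering data $\varphi_\pm$ has mass $M(\varphi_\pm)$, so it is also global under the same mass condition. Thus $\varphi\mapsto\varphi_\pm$ is a bijection of the stated set. To see that the flow, these maps and their inverses are smooth, split $\mathbb R$ into finitely many intervals on which $\int P(u)\,dt$ is small, and compose the local solution maps. ∎

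We turn to Proposition 4. For $\mathbf N=(N_1,\dots,N_4)$, let $N^*=\max_j N_j$, $N_*=\min_j N_j$ and

$$\mathcal E_{\mathbf N}=\mathcal E_R(\Delta_{N_1}z,\dots,\Delta_{N_4}z).$$

By (2.4) and (2.10), $\mathcal E_R$ is continuous on $(L^p)^4$. Hence $|\mathcal E_R(z)|\le\sum_{\mathbf N}|\mathcal E_{\mathbf N}|$ for almost every $t$.

**Lemma 5.** *Let $\rho=\min(\frac{1-\nu}4,\frac\nu8)$. For all $n\ge2$,*

$$
|\mathcal E_{\mathbf N}|\lesssim\min\Big(1,\frac{N^*}R\Big)\Big(\frac{N_*}{N^*}\Big)^\rho(N_1N_2N_3N_4)^{(\eta-\tau)/4}\,MK_R.\tag{4.2}
$$

*Proof.* Let $z_j=\Delta_{N_j}z$ and $\zeta_j=k_j-(-1)^jib$. Then

$$
\mathcal E_{\mathbf N}=c\int_{k_1-k_2+k_3-k_4=0}\Omega\;\widehat W(k_1-k_2)\,\overline{\widehat z_1(k_1)}\,\widehat z_2(k_2)\,\overline{\widehat z_3(k_3)}\,\widehat z_4(k_4),
$$

where

$$\Omega=\frac i2\sum_j(-1)^jf_R(\zeta_j)-a\prod_j\psi_R(\zeta_j).$$

By (2.8), $|\Omega|\lesssim R$. On the hyperplane of integration, $\frac i2\sum_j(-1)^j\zeta_j=2b=a$. This cancellation gives

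$$
\Omega=\frac i2\sum_j(-1)^j\big(f_R(\zeta_j)-\zeta_j\big)+a\Big(1-\prod_j\psi_R(\zeta_j)\Big).
$$

Restrict to the region $\langle k_1-k_2\rangle\sim L$. There $L\lesssim N^*$ and $|\zeta_1-\zeta_2|+|\zeta_3-\zeta_4|\lesssim L$. On the convex hull of the $\zeta_j$, (2.8) gives $|f_R'-1|+|\psi_R-1|\lesssim\min(1,N^*/R)$. Combining the two bounds on $\Omega$,

$$|\Omega|\lesssim\min(1,N^*/R)\,d_L .$$

By the Cauchy–Schwarz and Young inequalities,

$$
\Big\|\int|\widehat z_1(k)||\widehat z_2(k-\ell)|\,dk\Big\|_{L^2(\langle\ell\rangle\sim L)}\lesssim\min(L,N_1,N_2)^{1/2}\|z_1\|_2\|z_2\|_2.\tag{4.3}
$$

The left side vanishes unless the two largest of $L,N_1,N_2$ are comparable. The same holds for the pair $z_3,z_4$. Using (2.3), and summing only over such $L$, we obtain

$$
|\mathcal E_{\mathbf N}|\lesssim\min(1,N^*/R)\sum_LH_L(N_1,N_2)H_L(N_3,N_4)\prod_j\|z_j\|_2,
$$

where $H_L(N_1,N_2)=\big(d_LL^{-\nu}\min(L,N_1,N_2)\big)^{1/2}$.

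Put $\omega(N)=(N^{1-\nu}d_N)^{1/4}$. Up to exchanging $N_1$ and $N_2$, there are two cases.

- If $L\lesssim N_1\sim N_2$, then $H_L(N_1,N_2)\sim\omega(L)^2\lesssim(L/N_1)^{(1-\nu)/2}\omega(N_1)\omega(N_2)$.
- If $N_2\lesssim N_1\sim L$, then $\omega(L)\lesssim(L/N_2)^{(2-\nu)/4}\omega(N_2)$. So $H_L(N_1,N_2)\sim\omega(L)^2(N_2/L)^{1/2}\lesssim(N_2/L)^{\nu/4}\omega(N_1)\omega(N_2)$.

In both cases the gain is at least $\big(\min(L,N_1,N_2)/\max(L,N_1,N_2)\big)^{2\rho}$. Consequently

$$
\sum_LH_L(N_1,N_2)H_L(N_3,N_4)\lesssim\sum_L\Big(\frac{\min(L,N_*)}{\max(L,N^*)}\Big)^{2\rho}\prod_j\omega(N_j)\lesssim\Big(\frac{N_*}{N^*}\Big)^\rho\prod_j\omega(N_j).
$$

Finally, (2.7) and (2.5) give

$$
\omega(N)^4\|\Delta_Nz\|_2^4\lesssim N^{1-\nu-\alpha}d_N(N/d_N)^\beta MK_R\le N^{\eta-\tau}MK_R.\tag{4.4}
$$

This proves (4.2). ∎

*Proof of Proposition 4 for $n\ge3$.* Here $\tau>0$. Take $\eta=\tau/2$ and $\delta=\min(1,\tau/16)$. Since $\min(1,N^*/R)\le(N^*/R)^\delta$, summing (4.2) gives

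$$|\mathcal E_R(z)|\lesssim R^{-\delta}MK_R.$$

By Bernstein's inequality and (4.4), $\|z\|_p\lesssim\sum_N\omega(N)\|\Delta_Nz\|_2\lesssim(MK_R)^{1/4}$. Now integrate in time. ∎

## 5. Proof of Proposition 4 for $n=2$

Now $1<\alpha<2$, $\nu=2-\alpha$ and $\tau=0$, so (4.2) just fails to be summable. We recover the loss from the gain $N^{-\kappa}$ in (3.5). Put $\theta=\rho/(1+\rho)$ and fix

$$0<\eta<\min(\alpha-1,\;2-\alpha,\;\theta\kappa/4).$$

This is possible because $\kappa$ and $\rho$ do not depend on $\eta$.

### Step 1. A fixed-time bound for the nonlinearity

We have $T_{-a}F(u)=Uw$, where $U=e^{as}(W*|z|^2)=(e^{a\,\cdot}W)*|v|^2$. We claim that

$$
\|\Delta_N(Uw)\|_2\lesssim MN^{a-1}K_N^{1/2}.\tag{5.1}
$$

By (2.3), $e^{as}W(s)\lesssim1+|s|^{1-\alpha}$. Both $\gamma$ and $\alpha-1-\gamma$ lie in $(0,\frac12)$. The one-dimensional Hardy inequality, centred at an arbitrary point, therefore gives

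$$\int U|g||h|\,ds\lesssim M\|g\|_{H^{\alpha-1-\gamma}}\|h\|_{H^\gamma}.$$

Hence

$$
\|\Delta_N(Uh)\|_2\lesssim MN^{\alpha-1-\gamma}\|h\|_{H^\gamma}.\tag{5.2}
$$

Let $v_0=e^{-A^2/N^2}v$ and $w_0=e^{-as}v_0=e^{-(A-ia)^2/N^2}w$. The multipliers taking $w$ to $w-w_0$ and to $N^{-1}w_0'$ are $O(\min(1,\langle k\rangle/N))$. Since $\beta<2$,

$$
\|w-w_0\|_{H^\gamma}+N^{-1}\|w_0'\|_{H^\gamma}\lesssim N^{-\beta/2}K_N^{1/2}=N^{\gamma-a}K_N^{1/2}.\tag{5.3}
$$

Put $Y=\partial_s(W*|z|^2)$. Then $(\partial_s-a)(Uw_0)=Uw_0'+Yv_0$, and so

$$
\|\Delta_N(Uw)\|_2\lesssim\|\Delta_N(U(w-w_0))\|_2+N^{-1}\|\Delta_N(Uw_0')\|_2+N^{-1}\|\Delta_N(Yv_0)\|_2 .
$$

The first two terms satisfy (5.1), by (5.2) and (5.3).

For the third term, fix $L$. By (2.7) and (2.5),

$$c_{N_1}:=\|\Delta_{N_1}z\|_2\lesssim N_1^{-b}\langle N_1/L\rangle^{\beta/4}(MK_L)^{1/4}.$$

Since $b<\frac12$ and $\beta<\alpha$, (4.3) yields

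$$
\|\Delta_L(|z|^2)\|_2\lesssim\sum_{N_2\lesssim N_1\sim L}N_2^{1/2}c_{N_1}c_{N_2}+L^{1/2}\sum_{N_1\sim N_2\gtrsim L}c_{N_1}c_{N_2}\lesssim L^{1/2-a}(MK_L)^{1/2}.
$$

By (2.3), $\|\Delta_LY\|_2\lesssim L^{a-1/2}(MK_L)^{1/2}$. We use the Gaussian factor in $\widehat v_0$, then (2.5) and $a>\frac12$, to get

$$
\begin{aligned}
\|\Delta_N(Yv_0)\|_2&\lesssim N^{1/2}\sup_{|k|\lesssim N}|\widehat Y*\widehat v_0(k)|\\
&\lesssim N^{1/2}M^{1/2}\sum_L\langle L/N\rangle^{-10}\|\Delta_LY\|_2\lesssim MN^aK_N^{1/2}.
\end{aligned}
$$

This proves (5.1).

### Step 2. A long-time Strichartz estimate

We claim that

$$
\|\Delta_Nz\|_{L^4(I;L^p)}^4\lesssim N^{-2\kappa}d_N^{-1}B.\tag{5.4}
$$

Let $u_N=\chi_N(A)u$, so that $\|u_N\|_2^2\lesssim M$. The operator $\chi_N(A)$ is an integral of the dilations $e^{iyA}$ against a function with Gaussian decay. It is therefore bounded on every Sobolev space. Since $e^{iyA}D^\alpha=D^\alpha e^{-\alpha y}e^{iyA}$, we have $\chi_N(A)D^\alpha=D^\alpha\chi_N(A+i\alpha)$. Thus $i\partial_tu_N=D^\alpha u_N+G_N$, with

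$$G_N=D^\alpha\big(\chi_N(A+i\alpha)-\chi_N(A)\big)u+\mu\chi_N(A)F(u).$$

Pairing with $\phi\in\mathcal H$ and using (2.1) and (2.2), we find

$$
g_N:=T_{-a}G_N=m(A)\big(\chi_N(A+ia)-\chi_N(A-ia)\big)w+\mu\chi_N(A+ia)(Uw).
$$

By the derivative bound in (2.6), the first term has $H^{-\gamma}$ norm $\lesssim N^{a-1-\gamma}K_N^{1/2}$. By (2.6), (5.1) and (2.5), the second has $H^{-\gamma}$ norm

$$
\lesssim M\sum_L(L/N)^4e^{-cL^2/N^2}L^{a-1-\gamma}K_L^{1/2}\lesssim MN^{a-1-\gamma}K_N^{1/2}.
$$

Since $2(a-1-\gamma)=\eta-1$, another use of (2.5) gives

$$
\|g_N\|_{L^2(I;H^{-\gamma})}^2\lesssim(1+M)^2N^{\eta-1}(N/d_N)^{1+\eta}\mathcal K\le(1+M)^2N^{2\eta}d_N^{-1}\mathcal K .
$$

Split $I$ into at most $1+\|g_N\|_{L^2(I;H^{-\gamma})}^2$ intervals, on each of which $\|g_N\|_{L^2_tH^{-\gamma}}\le1$. Apply (3.5) to $u_N$ on each interval and add the fourth powers:

$$
\|\Delta_NT_bu_N\|_{L^4(I;L^p)}^4\lesssim N^{-4\kappa}(1+M)^2\big(1+(1+M)^2N^{2\eta}d_N^{-1}\mathcal K\big).
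$$

We have $T_bu_N=\chi_N(A-ib)z$. By (2.6) and Mikhlin's theorem, $\|\Delta_Nz\|_p\lesssim\|\Delta_NT_bu_N\|_p$. Since $\eta\le\kappa$ and $1\le R/d_N$, (5.4) follows.

### Step 3. Summation

Summing the fourth roots of (5.4) gives $\|z\|_{L^4(I;L^p)}^4\lesssim B$. Next, (2.4), (2.10) and (5.4) give

$$
\int_I|\mathcal E_{\mathbf N}|\,dt\lesssim d_{N^*}\prod_j\|\Delta_{N_j}z\|_{L^4(I;L^p)}\lesssim\frac{N^*}{N_*}(N^*)^{-\kappa/2}B.
$$

On the other hand, Lemma 5 gives

$$
\int_I|\mathcal E_{\mathbf N}|\,dt\lesssim\min\Big(1,\frac{N^*}R\Big)\Big(\frac{N_*}{N^*}\Big)^\rho(N^*)^\eta B.
$$

Take the geometric mean of these bounds, with weights $\theta$ and $1-\theta$ respectively. The powers of $N^*/N_*$ cancel. With $\delta=\theta\kappa/8$, we obtain

$$
\int_I|\mathcal E_{\mathbf N}|\,dt\lesssim\min(1,N^*/R)^{1-\theta}(N^*)^{-\theta\kappa/4}B\le R^{-\delta}(N^*)^{-\delta}B.
$$

This is summable over $\mathbf N$. The proofs of Proposition 4 and Theorem 1 are complete. ∎

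## 6. Proof of Proposition 2

Let $\mathcal L$ be a Fourier multiplier with symbol comparable to $\langle\xi\rangle^\alpha$, and consider

$$\Sigma=\sup\{P(\phi):\langle\phi,\mathcal L\phi\rangle=1\}.$$

If $\phi$ is a maximizer, then $Q=\Sigma^{-1/2}\phi$ satisfies

$$\mathcal LQ=F(Q),\qquad\langle Q,\mathcal LQ\rangle=1/\Sigma.$$

By the Hardy–Littlewood–Sobolev inequality, $P$ is continuous on $L^q$, where $q=\frac{4n}{2n-\alpha}\in(2,\frac{2n}{n-\alpha})$.

**(a)** Take $\mathcal L=D^\alpha+1$ and maximize over $\mathcal H$. A maximizer exists because the embedding $\mathcal H\subset L^q$ is compact [8]. By (1.2),

$$P(\phi)\le\frac{2}{M_*}M(\phi)\|D^a\phi\|_2^2\le\frac{\langle\phi,\mathcal L\phi\rangle^2}{2M_*}.$$

Near-optimizers of (1.2) can be dilated so that $M(\phi)=\|D^a\phi\|_2^2$. Hence $\Sigma=1/(2M_*)$, and both inequalities are equalities for $Q$. It follows that $M(Q)=\|D^aQ\|_2^2=M_*$. The solution $e^{it}Q$ does not scatter, since free solutions tend weakly to zero.

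**(b)** For small $\sigma>0$, let $\mathcal L$ have the symbol

$$|\xi|^\alpha-1-\alpha(\xi_1-1)+\sigma^2,$$

which is at least $\sigma^2$ by convexity. Maximize over all of $H^a(\mathbb R^n)$.

A maximizing sequence $\phi_j$ is bounded in $H^a$ and bounded away from zero in $L^q$. We have $\|\phi\|_q^q\lesssim\|\phi\|_{H^a}^2\sup_y\|\phi\|_{L^q(y+[0,1]^n)}^{q-2}$. By Rellich's theorem, after translating and passing to a subsequence, $\phi_j\to\phi\ne0$ weakly and almost everywhere. For a sequence that is bounded in $L^q$ and converges almost everywhere, the nonlocal Brezis–Lieb lemma [12] gives

$$P(\phi_j)=P(\phi)+P(\phi_j-\phi)+o(1).$$

With $\lambda=\langle\phi,\mathcal L\phi\rangle\in(0,1]$, this implies $1\le\lambda^2+(1-\lambda)^2$. So $\lambda=1$, the convergence is strong, and $\phi$ is a maximizer. Then

$$u(t,x)=e^{i(\alpha-1+\sigma^2)t}Q(x-\alpha te_1)$$

solves the focusing equation.

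To estimate its mass, test with $\phi=\sigma^{n/2}e^{ix_1}g(\sigma x)$, where $0\neq\widehat g\in C_c^\infty$. Then $\langle\phi,\mathcal L\phi\rangle\lesssim\sigma^2$ and $P(\phi)\sim\sigma^\alpha$, so $\Sigma\gtrsim\sigma^{\alpha-4}$. Therefore

$$M(Q)\le\sigma^{-2}\Sigma^{-1}\lesssim\sigma^{2-\alpha}\to0\qquad(\sigma\to0).$$

By dispersive decay and density, $\sup_y|\langle Q(\cdot-y),S(t)\varphi\rangle|\to0$ as $|t|\to\infty$, for every $\varphi\in L^2$. Hence $u$ does not scatter. ∎

## References

1. J. Bellazzini, V. Georgiev, E. Lenzmann, N. Visciglia, *On traveling solitary waves and absence of small data scattering for nonlinear half-wave equations*, arXiv:1808.08134.
2. Y. Cho, H. Hajaiej, G. Hwang, T. Ozawa, *On the Cauchy problem of fractional Schrödinger equation with Hartree type nonlinearity*, Funkcial. Ekvac. 56 (2013).
3. Y. Cho, G. Hwang, S. Kwon, S. Lee, *Profile decompositions and blowup phenomena of mass critical fractional Schrödinger equations*, arXiv:1208.2303.
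4. M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).
5. B. Dodson, *Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schrödinger equation when $d\ge3$*, J. Amer. Math. Soc. 25 (2012).
6. Z. Guo, Y. Wang, *Improved Strichartz estimates for a class of dispersive equations in the radial case and their applications to nonlinear Schrödinger and wave equations*, J. Anal. Math. 124 (2014); arXiv:1007.4299.
7. S. Herr, C. Yang, *Critical well-posedness and scattering results for fractional Hartree-type equations*, arXiv:1706.02073.
8. P.-L. Lions, *Symétrie et compacité dans les espaces de Sobolev*, J. Funct. Anal. 49 (1982).
9. B. Liu, A. Soffer, *The large time asymptotics of nonlinear multichannel Schrödinger equations*, arXiv:2501.07732.
10. Z. Ma, C. Miao, M. Rosenzweig, J. Zheng, *Global well-posedness and scattering for mass-critical Hartree equation*, arXiv:2609.28454.
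11. C. Miao, G. Xu, L. Zhao, *Global well-posedness and scattering for the mass-critical Hartree equation with radial data*, J. Math. Pures Appl. 91 (2009); arXiv:0801.3925.
12. V. Moroz, J. Van Schaftingen, *Groundstates of nonlinear Choquard equations: existence, qualitative properties and decay asymptotics*, J. Funct. Anal. 265 (2013).
13. I. Naumkin, P. Raphaël, *On small travelling waves to the mass critical fractional NLS*, arXiv:1712.04484.
14. A. Soffer, *Monotonic local decay estimates*, arXiv:1110.6549.
15. D. Yafaev, *Sharp constants in the Hardy–Rellich inequalities*, J. Funct. Anal. 168 (1999).
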